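# The Rayleigh limit of a convex frequency set, and a linear flatness theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an Ingham inequality for every convex frequency set $K\subset\mathbb R^d$, under a separation $Cd$ in the width norm of $K$. This is optimal for every $K$, up to the absolute constant $C$. It gives stable multivariate Vandermonde matrices and two-sided bounds for clustered nodes of arbitrary geometry. Applied to a lattice, it shows that Khinchine's flatness constant is $O(d)$. This is the conjectured order and improves the bound $O(d\sqrt{\log d})$.

## 1. Introduction

Let $K\subset\mathbb R^d$ be a convex body, not necessarily symmetric, and let $\Omega\subset[0,1)^d$ be a finite set of nodes. Put
$$A=\big(e^{2\pi i\alpha\cdot z}\big)_{z\in\Omega,\ \alpha\in K\cap\mathbb Z^d},\qquad \sigma_{\min}(A)=\min_{\|v\|_2=1}\|A^*v\|_2 .$$
Kunis and Nagel [KN] study $K=[0,n]^d$. Two questions underlie their work. How far apart must the nodes be for $A$ to be stable? What determines $\sigma_{\min}(A)$ when they are closer?

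The affinely invariant way to measure distance is the *width norm*
$$\|x\|_K=\max_{\xi,\xi'\in K}(\xi-\xi')\cdot x .$$
A set is *$s$-separated* if its distinct points are at distance at least $s$ in this norm.

### Previous results

- **Intervals and balls.** For $d=1$, separation greater than $1$ suffices [In]. For the ball, separation of order $d$ is sufficient [BKL] and necessary [OU]. John's theorem then gives $O(d^{3/2})$ for symmetric $K$ and $O(d^2)$ in general.
- **Cubes.** Max-norm separation of order $(\log d)/n$ suffices [KMPO, KNS]. These proofs use band-limited minorants. As Li [Li] notes, the minorant problem is open for other convex sets.
- **Lattices.** Here the question is Khinchine's flatness problem [KL]. The successive bounds include $O(d\log d)$ for symmetric bodies [Ba], and, for all bodies, $O(d^{3/2})$ [BLPS] and $d\,\mathrm{polylog}(d)$ [RR]. The best bound I know is $O(d\sqrt{\log d})$, due to Letwin, Reis and Rothvoss [LRR].
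- **Clusters.** Kunis and Nagel bound $\sigma_{\min}$ below by products of distances and show that these are not the right quantity for $d>1$. Li [Li] gives lower bounds from hyperplane geometry. Diab and Batenkov [DB] find the orders of all singular values for well-separated clusters of given shapes and a common size.

### New results

**Theorem 1.** There are an absolute constant $C_0\ge1$ and constants $c_d>0$ with the following property. For every convex body $K\subset\mathbb R^d$, every $C_0d$-separated set $Z\subset\mathbb R^d$, and every finitely supported $v$,
$$\int_K\Big|\sum_{z\in Z}v_ze^{2\pi i\xi\cdot z}\Big|^2d\xi\ \ge\ c_d\operatorname{vol}(K)\sum_{z}|v_z|^2. \tag{1}$$
Conversely, for every $K$ and every $s<d/(\pi e)$, there is an $s$-separated set for which (1) fails with any positive constant.

The converse is a standard volume argument; compare [OU].

**Corollary 2.** If $\Omega+\mathbb Z^d$ is $C_0d$-separated, then $\sigma_{\min}(A)^2\ge c_d\operatorname{vol}K$.

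For example, nodes with wrap-around max-norm separation $\Delta$ are stably interpolated in *total* degree $n\ge C_0d/\Delta$. Inscribing a cube and using [KMPO] requires order $d\log d/\Delta$. A grid shows that $n\ge d(1/\Delta-1)$ can be necessary.

**Corollary 3 (linear flatness).** If $K\cap\mathbb Z^d=\emptyset$, then $\|m\|_K<C_0d$ for some $m\in\mathbb Z^d\setminus\{0\}$.

For clusters, fix an integer $\lambda\ge1$ and put $Z=\Omega+\mathbb Z^d$. For $z\in Z$, let $\mathcal C(z)$ be the minimum of $\max_{\|x\|_K\le1}|p(x)|$ over polynomials $p$ with
$$\deg p<\lambda,\qquad p(0)=1,\qquad p(z'-z)=0\quad\text{for all }z'\in Z\text{ with }0<\|z'-z\|_K\le1 .$$
Put $\mathcal C=\max_z\mathcal C(z)$.

**Theorem 4.** Suppose every closed ball of radius $2C_0d\lambda$ centred in $Z$ contains at most $\lambda$ points of $Z$. Then
$$c_{d,\lambda}\frac{\sqrt{\operatorname{vol}K}}{\mathcal C}\ \le\ \sigma_{\min}(A)\ \le\ e^{4\pi}2^{d/2}\frac{\sqrt{\operatorname{vol}K}}{\mathcal C}.$$

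The constants do not depend on $K$, the number of nodes, or the shapes and scales of the clusters. A product of affine functions gives $\mathcal C(z)\le\prod 2/\|z'-z\|_K$, the analogue of the cluster complexity in [KN].

The constants $c_d$ and $c_{d,\lambda}$ come from compactness and are not explicit. I do not decide whether the factor $\log d$ is needed for the cube under max-norm separation.

### Method

We construct a plurisubharmonic (psh) weight that is non-integrable at every node, with one node an isolated point of non-integrability. Hörmander's theorem then produces a Lagrange function.

The weight is built by the induction on local discrepancies used for Fujita's conjecture [AS, He]. Han [Ha] recently obtained a linear bound for that conjecture; his results are not used here. Our main estimate, Proposition 9, says that the step in dimension $k$ costs bandwidth $O(\sqrt{d/k}\,\log(6d/k))$. These costs sum to $O(d)$. Weak limits in the style of Beurling and Benjamini–Schramm then give stability.

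## 2. Preliminaries

In Sections 2–6, $C$ denotes absolute constants. Write $E$ for the Euclidean unit ball, $w=x+iy$ for points of $\mathbb C^d$, and $h_P$ for the support function of $P$. For bounded Borel $\Gamma$, let
$$PW_\Gamma=\Big\{f(w)=\int_\Gamma F(\xi)e^{-i\xi\cdot w}d\xi:\ F\in L^2\Big\},$$
with the norm of $L^2(\mathbb R^d)$. Restricting such functions, or their derivatives, to a separated set is a bounded map into $\ell^2$.

We use Hörmander's theorem [Hö] in the following form.

**(H)** Let $\Phi$ be psh on $\mathbb C^d$ with $\Phi\le h_P(y)+\mathrm{const}$, and let $\delta>0$. Let $\chi\in L^2(\mathbb C^d)$ be smooth and supported in $\{|y|\le1\}$, with $\int|\bar\partial\chi|^2e^{-2\Phi}<\infty$. Then there is $f\in PW_{P+\delta E}$ such that $|f-\chi|^2e^{-2\Phi}$ is locally integrable.

To obtain this, solve $\bar\partial(\chi-f)=\bar\partial\chi$ with the weight $2\Phi+2\delta\sqrt{1+|y|^2}$. Its Levi form is bounded below on the support of $\chi$. Then apply the Paley–Wiener theorem.

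**Normalization.** Until the last step of Section 7, fix $K$ with $0\in\operatorname{int}K$. Let $B=(K-K)^\circ$ be the unit ball of the width norm. "Separated" will mean $10$-separated.

By Pisier's theorem on regular $M$-ellipsoids [Pi, Cor. 7.16], we may choose linear coordinates so that
$$N(tE,K-K)\le e^{Ctd},\qquad N(tE,B)\le e^{Ctd}\qquad(0<t\le1). \tag{2}$$
Here $N(P,P')$ is the least number of translates of $P'$ that cover $P$.

**Lemma 5.** Let $1\le k\le d$, $t=k/(6d)$ and $Q=K+t^2E$.

(a) A translate of $2B+2t^2E$ contains at most $e^{Ck}$ points of a separated set.

(b) There is a finite list of translates of $2K$ such that every point of $Q-tQ$ lies in at least a fraction $e^{-Ck}$ of them.

*Proof.* (a) By (2), the set is covered by $e^{Ck}$ translates of $4B$. Each contains at most one point.

(b) We have $Q-tQ\subset K-tK+2t^2E$. By (2), $t^2E$ is covered by $e^{Ck}$ translates of $t(K-K)$. Hence $Q-tQ$ is covered by $e^{Ck}$ translates of $(1+2t)K-3tK$, and it suffices to treat this last body.

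Let $X$ be uniform in $K$, and let $p\in K$. The event $X\in3tp+(1-3t)K$ has probability $(1-3t)^d\ge e^{-k}$. On this event,
$$(1+2t)K-3tp\subset -X+(2-t)K .$$
Choose a finite set $F\subset K$ with $-3tK\subset-3tF+tK$. By the law of large numbers, there is a finite sample of $X$ in which each of the events for $p\in F$ has frequency at least $e^{-k}/2$. Take the corresponding translates $-X+2K$. ∎

## 3. A psh function with prescribed poles

**Lemma 6.** Let $0<t\le1/6$ and $Q=K+t^2E$. Put
$$\gamma=320\pi\,t^{-1/2}\log(1/t),\qquad P=\gamma(Q-tQ).$$
Suppose the sets $z+B+t^2E$, for $z\in Y\subset\mathbb R^d$, are disjoint. Then there is a psh function $u\le h_P(y)+2$ on $\mathbb C^d$ that is locally bounded off $Y$. It satisfies $u(w)=\log|w-z|+O(1)$ on balls of a fixed radius about the points $z\in Y$, uniformly in $z$.

*Proof.* Set
$$W=\frac1{10\log(1/t)},\quad r=\sqrt t\,W,\quad r'=W-r\ge\frac W2,\quad\theta=\pi\sqrt t<\frac\pi2,\quad\varepsilon=t^9 .$$

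*Step 1: one variable.* On the strip $-r'<\operatorname{Im}\zeta<r$, define
$$g(\zeta)=\frac{\sinh(\pi\zeta/2W)}{\sinh(\pi(\zeta-2ir)/2W)} .$$
Write $\pi\zeta/2W=\sigma+i\tau$, so that $0<\theta-2\tau<\pi$. Then
$$|g|^2=\frac{\sinh^2\sigma+\sin^2\tau}{\sinh^2\sigma+\sin^2(\theta-\tau)}<1,$$
because $\sin^2(\theta-\tau)-\sin^2\tau=\sin\theta\sin(\theta-2\tau)$. The only zero of $g$ is a simple one at $0$. The formula gives three lower bounds.

- If $|\operatorname{Re}\zeta|\ge1/2$, then $|g|\ge\tanh(\pi/4W)\ge e^{-\varepsilon}$.
- If $\operatorname{Im}\zeta\ge r/2$, then $|g|\ge\sin(\theta/4)/\sin(3\theta/4)\ge1/3$.
- If $\operatorname{Im}\zeta\le-r'/2$, then $|\sin\tau|\ge\sin(\pi/8)>1/3$. Hence $|g|\ge|\sin\tau|/(|\sin\tau|+\theta)\ge e^{-3\theta}$.

*Step 2: one pole.* On the tube $\mathcal T=\{h_Q(y)<r,\ h_Q(-y)<r'\}$, put
$$G(w)=\max_{p\in Q}\log|g(p\cdot w)| .$$
This function is negative, psh, continuous off $0$, and equal to $\log|w|+O(1)$ near $0$.

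If $\|x\|_K\ge1$, some $p\in K$ has $|p\cdot x|\ge1/2$, so $G\ge-\varepsilon$. Also
$$G\ge-\log3\ \text{ if }h_Q(y)\ge r/2,\qquad G\ge-3\theta\ \text{ if }h_Q(-y)\ge r'/2. \tag{3}$$

*Step 3: localization in $x$.* On $\mathcal T$, define
$$G_1=\begin{cases}G+2\varepsilon,&x\in B,\\ \max\{G+2\varepsilon-3\varepsilon t^{-4}\operatorname{dist}(x,B)^2,\ 0\},&x\notin B,\end{cases}$$
where the distance is Euclidean. The first entry of the maximum is positive near points with $x\in\partial B$. Moreover,
$$|y|^2-\operatorname{dist}(x,B)^2=\max_{a\in B}\big(|y|^2-|x-a|^2\big)$$
is a maximum of pluriharmonic functions. Hence $G_1+3\varepsilon t^{-4}|y|^2$ is psh.

The support of $G_1$ lies over the interior of $B+t^2E$. By disjointness,
$$U(w)=\sum_{z\in Y}G_1(w-z)+3\varepsilon t^{-4}|y|^2$$
is psh on $\mathcal T$ and satisfies the lower bounds (3). On $\mathcal T$ we have $|y|\le t^{-2}$, so $U\le2t^9+3t\le\theta$.

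*Step 4: extension in $y$.* Consider the convex functions
$$U_1=\frac{8h_Q(y)}r-6,\qquad U_2=\theta\Big(\frac{16h_Q(-y)}{r'}-12\Big).$$
Use $U_1$ only on $\{h_Q(y)>r/2\}$, and $U_2$ only on $\{h_Q(-y)>r'/2\}$. Let $u(w)$ be the maximum of those of $U,U_1,U_2$ that are defined at $w$.

Near the boundary of its domain, each function is dominated by another:

- On $\partial\mathcal T$, either $U_1=2>\theta$ or $U_2=4\theta>\theta$.
- Where $h_Q(y)=r/2$, we have $U_1=-2$, while either $U\ge-\log3$ or $U_2>0$.
- Where $h_Q(-y)=r'/2$, we have $U_2=-4\theta$, while either $U\ge-3\theta$ or $U_1>0$.

Thus $u$ is psh on $\mathbb C^d$, and $u=U$ for small $|y|$. The growth bound follows from $8/r\le\gamma$ and $16\theta/r'\le\gamma t$. ∎

**Lemma 7.** In the setting of Lemma 6, there is $n_0$, independent of $Y$, with the following property. For $n\ge n_0$, every square-summable family of Taylor polynomials of degree $<n$ at the points of $Y$ is attained by some $f\in PW_{2nP}$.

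*Proof.* Multiply the polynomials by translates of a small fixed cutoff, and let $\chi$ be the sum. Apply (H) with $\Phi=(n+d)u$ and $\delta=1$. Local integrability forces $f-\chi$ to vanish to order at least $n$ on $Y$. Finally, $(n+d)P+E\subset2nP$ for large $n$. ∎

## 4. Log canonical weights

Let $\mathcal O$ be the ring of holomorphic germs at $0\in\mathbb C^d$, with maximal ideal $\mathfrak m$. A *weight* is a formal product $\mathfrak a=\prod_j\mathfrak a_j^{c_j}$ of ideals with nonnegative exponents. Unit ideals and factors with exponent zero are ignored.

Put $|\mathfrak a|=\prod_j|\mathfrak a_j|^{c_j}$, where $|\mathfrak a_j|$ is the Euclidean norm of a tuple of generators. The weight is *log canonical* (lc) if $|\mathfrak a|^{-2s}$ is integrable near $0$ for every $s<1$. For lc $\mathfrak a$ and an ideal $\mathfrak b\subset\mathfrak m$, put
$$\operatorname{lct}(\mathfrak a;\mathfrak b)=\max\{c\ge0:\ \mathfrak a\mathfrak b^c\text{ is lc}\}.$$
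We use three known facts.

**(L1)** For fixed nonzero proper ideals, the exponents giving an lc weight form a compact convex rational polytope [LM, §2]. Lowering exponents or enlarging ideals preserves the lc property. If $\mathfrak x$ is generated by $k$ independent linear forms, then $\mathfrak x^c$ is lc exactly when $c\le k$.

**(L2)** If $\mathfrak a(\mathfrak b+\mathfrak c)^c$ is lc, then $\mathfrak a\mathfrak b^\mu\mathfrak c^{c-\mu}$ is lc for some $\mu\in[0,c]$.

This follows from the Mustață–Takagi summation formula for multiplier ideals, in the form given in [JM]:
$$\mathcal J(\mathfrak a(\mathfrak b+\mathfrak c)^c)=\sum_\mu\mathcal J(\mathfrak a\mathfrak b^\mu\mathfrak c^{c-\mu}).$$
Add $\mathfrak m^N$ to every ideal, which makes it algebraic, and multiply all exponents by $s<1$. In a local ring, some summand must then be the unit ideal. Let $s\to1$ and $N\to\infty$. A weight is lc exactly when all these truncations are [LM, §2].

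**(L3)** Fix $d$ and the exponents of $\mathfrak a$, and let all the ideals vary. Then the numbers $\operatorname{lct}(\mathfrak a;\mathfrak b)$ contain no infinite strictly increasing sequence.

This follows from the main theorem of [LM]: if polytopes as in (L1) converge in the Hausdorff metric, their limit is contained in all but finitely many of them.

For an lc weight, define
$$I(\mathfrak a)=\{f\in\mathfrak m:\operatorname{lct}(\mathfrak a;(f))=0\},\qquad b(\mathfrak a)=\operatorname{lct}(\mathfrak a;\mathfrak m).$$
These are the ideal of the minimal lc centre and Helmke's local discrepancy. The next lemma is a local form of his argument [He].

**Lemma 8.** Let $\mathfrak a$ be lc, let $I=I(\mathfrak a)$, and let $\mathfrak b\subset\mathfrak m$ be an ideal.

(a) $I$ is a prime ideal, and $\operatorname{lct}(\mathfrak a;\mathfrak b)=0$ if and only if $\mathfrak b\subset I$.

(b) If $\mathfrak b\subset I+\mathfrak m^q$ and $\mathfrak a\mathfrak b^c$ is lc, then $b(\mathfrak a\mathfrak b^c)\le b(\mathfrak a)-cq$.

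(c) $b(\mathfrak a)$ is at most the Krull dimension of $\mathcal O/I$.

(d) If $c=\operatorname{lct}(\mathfrak a;\mathfrak b)>0$, then $I(\mathfrak a\mathfrak b^c)\supsetneq I$.

*Proof.* (a) By (L2),
$$\operatorname{lct}(\mathfrak a;\mathfrak b+\mathfrak c)\le\operatorname{lct}(\mathfrak a;\mathfrak b)+\operatorname{lct}(\mathfrak a;\mathfrak c).$$
With monotonicity and finite generation, this shows that $I$ is an ideal and gives the equivalence. If $f,g\in\mathfrak m\setminus I$, convexity makes $\mathfrak a(f)^c(g)^c$ lc for small $c>0$. So $fg\notin I$.

(b) If $\mathfrak a\mathfrak b^c\mathfrak m^s$ is lc, then by (L2) so is $\mathfrak aI^\mu\mathfrak m^{q(c-\mu)+s}$ for some $\mu$. By (a), $\mu=0$. Thus $qc+s\le b(\mathfrak a)$.

(c) Let $k$ be the dimension and $b=b(\mathfrak a)$. If $k=0$, then $I=\mathfrak m$ and $b=0$. Otherwise, $k$ generic linear forms generate a reduction $\mathfrak x$ of the maximal ideal of $\mathcal O/I$. So for some $N$ we have $\mathfrak m^{N+j}\subset\mathfrak x^j+I$ for all $j$. Hence $\mathfrak a(\mathfrak x^j+I)^{b/(N+j)}$ is lc. As in (b), $\mathfrak x^{jb/(N+j)}$ is lc. Letting $j\to\infty$ gives $b\le k$.

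(d) The ideal $I(\mathfrak a\mathfrak b^c)$ contains both $I$ and $\mathfrak b$, and $\mathfrak b\not\subset I$. ∎

## 5. Counting dimensions per node

Let $\mathcal X$ be the compact space of separated sets containing $0$, with the topology of local convergence. A random $Z\in\mathcal X$ is *unimodular* if
$$\mathbb E\sum_{z\in Z}F(Z,z)=\mathbb E\sum_{z\in Z}F(Z-z,-z)$$
for every Borel $F\ge0$. A separated lattice is an example. So is a finite separated set translated so that a uniformly random point of it lies at $0$. An object attached to $Z$ is *equivariant* if it commutes with moving the origin to another node.

We use the following standard facts [AL, especially §§2 and 5].

- Unimodularity is preserved by weak limits and by attaching independent uniform labels to the nodes. It is also preserved by passing to an equivariant subset conditioned to contain $0$.
- A property that holds almost surely at $0$ holds almost surely at every node.
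- Bounded equivariant operators on $\ell^2(Z;\mathbb C^N)$ form a von Neumann algebra with finite trace $T\mapsto\mathbb E\operatorname{tr}T(0,0)$.

For an equivariant closed subspace $V$, let $\operatorname{Dim}V$ be the trace of its projection. This dimension is monotone, and for equivariant $T$,
$$\operatorname{Dim}\overline{V+V'}+\operatorname{Dim}(V\cap V')=\operatorname{Dim}V+\operatorname{Dim}V',\qquad\operatorname{Dim}\overline{TV}\le\operatorname{Dim}V. \tag{4}$$

Write $\mathcal O_z$ and $\mathfrak m_z$ for the local ring at $z$ and its maximal ideal. A family of ideals is called measurable if its spaces of jets are.

**Proposition 9.** For $1\le k\le d$, there is a number $\kappa_k\le C\sqrt{d/k}\,\log(6d/k)$ with the following property.

Let $Z$ be unimodular, and let $H\subset Z$ be equivariant with $\mathbb P(0\in H)>0$. Let $I_z\subset\mathcal O_z$, for $z\in H$, be measurable equivariant ideals whose quotients have Krull dimension at least $k$. Then for some integer $q\ge1$, the space
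$$\mathcal H=\{f\in PW_{q\kappa_kK}:\ f\in I_z+\mathfrak m_z^q\text{ for all }z\in H\}$$
satisfies $\mathbb P(0\in H,\ \mathcal H\not\subset I_0)>0$.

*Proof.* Take $t=k/(6d)$, and let $Q,\gamma,P$ be as in Lemma 6. Put
$$\ell(n)=\mathbb E\big[\mathbf 1_{0\in H}\dim_{\mathbb C}\mathcal O/(I_0+\mathfrak m^n)\big].$$
The associated graded ring of $\mathcal O/I_0$ contains a polynomial ring in $k$ linear forms. Therefore
$$\ell(n)\ge\mathbb P(0\in H)\,n^k/k!. \tag{5}$$

Identify $\mathcal O_z/(I_z+\mathfrak m_z^n)$ with the orthogonal complement of the jets of $I_z$ among polynomials of degree $<n$ in $w-z$. Let $J_nf$ be the family of classes of $f$ at the points of $H$. Define
$$\rho_n(\Gamma)=\operatorname{Dim}\overline{J_n(PW_\Gamma)} .$$

*A lower bound for $\rho_n(2nP)$.* Label the nodes independently. Let $Y$ consist of the nodes $z$ having the largest label in $z+2B+2t^2E$. Then $Y$ satisfies the hypothesis of Lemma 6. By Lemma 5(a), $\mathbb P(0\in Y\mid Z)\ge e^{-Ck}$.

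For $n\ge n_0$, Lemma 7 shows that $J_n(PW_{2nP})$ projects onto the entire $\ell^2$-sum of the quotients at $H\cap Y$. Hence
$$\rho_n(2nP)\ge e^{-Ck}\ell(n). \tag{6}$$

*Passing from $P$ to $K$.* By (4), $\rho_n$ is monotone and submodular.

It is also translation invariant. Translating $\Gamma$ by $\xi$ multiplies the germ at $z$ by $e^{-i\xi\cdot z}e^{-i\xi\cdot(w-z)}$. The second factor acts as an invertible equivariant operator. The first is a unimodular scalar at each node, so it does not change the diagonal blocks of a projection.

We now use the standard proof of Shearer's inequality. Scale the cover in Lemma 5(b) by $2n\gamma$. Its members cut $2nP$ into atoms $\Gamma_1,\Gamma_2,\dots$. Put
$$\nu_j=\rho_n(\Gamma_1\cup\dots\cup\Gamma_j)-\rho_n(\Gamma_1\cup\dots\cup\Gamma_{j-1})\ge0 .$$
By submodularity, the sum of $\nu_j$ over the atoms in any one member is at most $\rho_n(4n\gamma K)$. Averaging over the members gives $e^{-Ck}\rho_n(2nP)\le\rho_n(4n\gamma K)$. With (6), this yields an absolute constant $C_1$ such that
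$$\rho_n(4n\gamma K)\ge e^{-C_1k}\ell(n)\qquad(n\ge n_0).$$

*Comparing two orders of jets.* Fix an absolute integer $\Lambda>e^{C_1}$. Some $q\ge n_0$ satisfies $\ell(\Lambda q)>e^{C_1k}\ell(q)$, since otherwise iteration would contradict (5). Put $n=\Lambda q$ and $\kappa_k=4\Lambda\gamma$. Then
$$\rho_n(q\kappa_kK)>\ell(q). \tag{7}$$

Let $J$ be the restriction of $J_n$ to $PW_{q\kappa_kK}$. Let $\Pi$ be the orthogonal projection that reduces each class modulo $I_z+\mathfrak m_z^q$. Its trace is $\ell(q)$, and $\mathcal H=\ker\Pi J$.

If the conclusion fails, then almost surely $\ker\Pi J\subset\ker J$. Thus
$$\operatorname{ran}J=J\big((\ker\Pi J)^\perp\big)\subset\overline{\operatorname{ran}(JJ^*\Pi)} .$$
By (4), the last space has dimension at most $\ell(q)$. This contradicts (7). ∎

## 6. Isolating one node

Put $R=1+\sum_{k=1}^d\kappa_k$. Since $x^{-1/2}\log(6/x)$ is decreasing and integrable on $(0,1]$, we have $R\le Cd$.

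**Proposition 10.** Let $Z$ be unimodular. With positive probability there is $f\in PW_{RK}$ with $f(0)=1$ and $f=0$ on $Z\setminus\{0\}$.

*Proof.* A *state* is a finite list of equivariant closed subspaces $\mathcal H_j\subset PW_{a_jK}$ and rational numbers $c_j>0$, with $a_j$ and $c_j$ deterministic. Its *cost* is $\sum c_ja_j$. At each node it defines the weight
$$\mathfrak a_z=\prod_j(\mathcal H_j\mathcal O_z)^{c_j}.$$
We say that the state has *level $\beta$* if two conditions hold:

- $\mathfrak a_0$ is lc with positive probability;
- almost surely, if $\mathfrak a_0$ is lc then $b(\mathfrak a_0)\le\beta$.

The empty state has level $d$ and cost $0$.

The objects below are measurable. For truncated ideals, being lc is a constructible condition on finitely many Taylor coefficients. So the condition $f\in I(\mathfrak a_0)$ is Borel in $(Z,f)$. Its projections to finite jets are analytic sets, hence universally measurable. We discard invariant null sets as needed.

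*Step 1: from level $k$ to level $k-1$, at cost at most $\kappa_k$.* Suppose the state has a rational level $\beta\in(k-1,k]$. Let
$$H=\{z:\ \mathfrak a_z\text{ is lc and }b(\mathfrak a_z)>k-1\}.$$
If $\mathbb P(0\in H)=0$, the state already has level $k-1$.

Otherwise, Lemma 8(c) allows us to apply Proposition 9 to $I_z=I(\mathfrak a_z)$. We obtain $q$ and $\mathcal H$. Put $\mathfrak b_z=\mathcal H\mathcal O_z$.

On the event $0\in H$, the number $\operatorname{lct}(\mathfrak a_0;\mathfrak b_0)$ is rational. By (L3), there is a largest value $c^*$ that it takes with positive probability. Proposition 9 and Lemma 8(a) give $c^*>0$. Append $\mathcal H$ to the state with exponent
$$c=\min\{c^*,\ (\beta-k+1)/q\}.$$

The new weight at $0$ is lc with positive probability. By Lemma 8(b), nodes of $H$ that remain lc have $b\le\beta-cq$. All other lc nodes have $b\le k-1\le\beta-cq$. So the level drops by $cq$, while the cost rises by $cq\kappa_k$.

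If level $k-1$ has not been reached, then $c=c^*$. The new set $H$ is contained in the old one. Almost surely, each of its nodes had threshold exactly $c^*$, so its prime ideal $I_z$ has strictly increased by Lemma 8(d). Chains of primes in $\mathcal O$ have length at most $d$. Hence the procedure reaches level $k-1$ after at most $d+1$ repetitions. The added cost is at most $\kappa_k$.

We thus reach a state of level $0$ and cost at most $R-1$.

*Step 2: breaking the tie.* Apply Lemma 6 with $Y=Z$ and with $t$ so small that $t^2E\subset B$. This gives $u$ and $P$. Choose a rational $\delta\in(0,1)$ with $\delta P+\delta E\subset K$.

Because the level is $0$, almost surely no weight $\mathfrak m_z^\delta\mathfrak a_z$ is lc. Clear denominators to write $\mathfrak a_z=\mathfrak c_z^{1/N}$, where $\mathfrak c_z$ is an ideal. Then $N\operatorname{lct}(\mathfrak m_z^\delta;\mathfrak c_z)<1$. By (L3), there is a single $s\in(0,1)$ such that almost surely no $\mathfrak m_z^\delta\mathfrak a_z^s$ is lc.

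Fix a realization with this property in which $\mathfrak a_0$ is lc. Put
$$\varphi_j(w)=\log\sup\{|f(w)|:f\in\mathcal H_j,\ \|f\|\le1\},\qquad\Phi=\delta u+s\sum_jc_j\varphi_j .$$
Then $\Phi$ is psh and $\Phi\le h_{\delta P+(R-1)K}(y)+\mathrm{const}$.

Near each node $z$, the function $e^{\varphi_j}$ is comparable to $|\mathcal H_j\mathcal O_z|$. One inequality holds because finitely many elements of $\mathcal H_j$ generate the ideal. The other is Cartan's theorem on division with bounds [GR, §II.D].

It follows that $e^{-2\Phi}$ is non-integrable at every node. It is locally integrable on a punctured ball about $0$, since $\mathfrak a_0$ is lc and $s<1$.

Apply (H) to a cutoff $\chi$ supported in that ball and equal to $1$ near $0$. We obtain $f\in PW_{RK}$. The function $f-\chi$ is holomorphic near each node, and integrability forces it to vanish there. ∎

## 7. Proof of the inequality in Theorem 1

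In Steps 1–3, constants may depend on $K$ and $d$. For a square-summable sequence $v$ on a separated set, put
$$e_a(v)=\Big\|\sum_zv_ze^{-i\xi\cdot z}\Big\|_{L^2(aK)} .$$
We have $e_a(v)\le C_a\|v\|$, uniformly in the set. Call $v$ an *$a$-relation* if $e_a(v)=0$. Equivalently, $\sum v_zf(z)=0$ for all $f\in PW_{aK}$.

We claim that $e_{R+2}(v)\ge c(K)\|v\|$ on all finite separated sets, with $c(K)>0$. Suppose instead that there are unit vectors $v$ with $\eta=e_{R+2}(v)$ arbitrarily small. Fix $h\in PW_K$ with $h(0)=1$ and $|h(x)|\le Ce^{-\sqrt{|x|}}$. The Fourier transform of a suitable Gevrey bump will do.

*Step 1: a decaying exact relation.* Put $v_z^x=v_zh(z-x)$. Fubini and Plancherel give
$$\int\|v^x\|^2dx=\|h\|^2,\qquad\int\Big(\eta^{-2}e_{R+1}(v^x)^2+\sum_z|v_z^x|^2e^{\sqrt{|z-x|}}\Big)dx\le C .$$
So for some $x$ with $v^x\ne0$, the second integrand is at most $C\|v^x\|^2$.

Translate $x$ to $0$, normalize, and pass to a subsequential limit as $\eta\to0$. The weighted bound prevents loss of mass. We obtain a separated set $Z$ and a unit $(R+1)$-relation $v$ on it, with
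$$|v_z|\le Ce^{-\sqrt{|z|}/2}.$$

*Step 2: relations at a positive proportion of nodes.* Let $Z_L=\{z:|v_z|\ge e^{-L}\}$. For large $L$ we have $1\le|Z_L|\le CL^{2d}$. Hence there are arbitrarily large $L$ with $|Z_{4L}|\le4^{2d+1}|Z_L|$. We consider only such $L$. Since $v\in\ell^1$, its $\ell^2$-norm outside $Z_{4L}$ is at most $Ce^{-2L}$.

Choose $Y\subset Z_L$ with $|Y|\ge c|Z_L|$, so sparse that the matrix $(h(z-z'))_{z,z'\in Y}$ is within $1/2$ of the identity in operator norm. For $a\in\ell^2(Y)$, put $g=\sum_{z\in Y}a_zh(\cdot-z)$. Then $(v_zg(z))_z$ is an $R$-relation. Its norm is at least $e^{-L}\|a\|/2$, and its norm outside $Z_{4L}$ is at most $Ce^{-2L}\|a\|$.

These relations form a space of dimension $|Y|$. Its unit vectors have norm at most $Ce^{-L}$ outside $Z_{4L}$. If $\Pi$ is the projection onto this space, then for large $L$,
$$\sum_{z\in Z_{4L}}\Pi(z,z)\ge|Y|/2\ge2c_1|Z_{4L}|,$$
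with $c_1>0$ independent of $L$.

Thus $\Pi(z,z)\ge c_1$ for at least a fraction $c_1$ of the points $z\in Z_{4L}$. For such $z$, the restriction of $\Pi\delta_z$ to $Z_{4L}$ has norm at most $1$, value at least $c_1$ at $z$, and $e_R\le Ce^{-L}$.

*Step 3: contradiction.* For $\eta\ge0$, let $\mathcal X_\eta\subset\mathcal X$ consist of the sets carrying a sequence $v$ with
$$\|v\|\le1,\qquad|v_0|\ge c_1,\qquad e_R(v)\le\eta .$$
By weak compactness, these sets are closed and $\bigcap_{\eta>0}\mathcal X_\eta=\mathcal X_0$.

Move a uniformly random point of $Z_{4L}$ to the origin, and take a weak limit of the laws as $L\to\infty$. The limit is unimodular. By Step 2, it lies in $\mathcal X_0$ with probability at least $c_1$.

In this random set, let $Z^*$ be the set of nodes at which some $R$-relation is nonzero. Conditioned on $0\in Z^*$, the set $Z^*$ is unimodular. Almost surely it carries an $R$-relation with $v_0\neq0$. The function $f$ from Proposition 10 gives $0=\sum v_zf(z)=v_0$, a contradiction. This proves the claim.

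*Step 4: uniformity in $K$.* After rescaling, the claim gives (1) for separation $s_0=10(R+2)/(2\pi)=O(d)$, with a constant depending on $K$.

Inequality (1) is invariant under affine maps of $K$ and the dual linear maps of $Z$. By John's theorem we may assume $E\subset K\subset dE$. By compactness, there are finitely many bodies $K_i$ such that every such $K$ satisfies $K_i\subset K\subset2K_i$ for some $i$. A set that is $2s_0$-separated for $K$ is $s_0$-separated for $K_i$. Taking the least of finitely many constants proves (1). ∎

## 8. Consequences and sharpness

**Proof of Corollary 2.** Apply (1) with coefficients $n^{-d/2}v_z$ at the points $z+m$, where $z\in\Omega$ and $m\in\{0,\dots,n-1\}^d$. The integrand is $|\sum_{z\in\Omega}v_ze^{2\pi i\xi\cdot z}|^2$ times the Fejér kernel. That kernel converges vaguely to $\sum_{\alpha\in\mathbb Z^d}\delta_\alpha$. Since $K$ is compact, letting $n\to\infty$ gives
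$$\sum_{\alpha\in K\cap\mathbb Z^d}\Big|\sum_{z\in\Omega}v_ze^{2\pi i\alpha\cdot z}\Big|^2\ge c_d\operatorname{vol}(K)\|v\|^2. \qquad∎$$

**Proof of Corollary 3.** If $\mathbb Z^d$ is $C_0d$-separated, Corollary 2 with $\Omega=\{0\}$ gives $|K\cap\mathbb Z^d|>0$. ∎

**Proof of the converse in Theorem 1.** For large $L$, take a maximal $s$-separated $L\mathbb Z^d$-periodic set. It has at least $L^d/(s^d\operatorname{vol}B)$ points per period.

Suppose it satisfies (1) with some positive constant. By the proof of Corollary 2, the number of points per period is at most
$$|K\cap L^{-1}\mathbb Z^d|=(1+o(1))L^d\operatorname{vol}K .$$
If this holds for arbitrarily large $L$, the Brunn–Minkowski and Santaló inequalities give
$$s^{-d}\le\operatorname{vol}K\operatorname{vol}B\le2^{-d}(\operatorname{vol}E)^2\le(\pi e/d)^d. \qquad∎$$

**Proof of Theorem 4.** Put $r=2C_0d\lambda$.

*Lower bound.* As in Corollary 2, it suffices to prove (1) for $Z$ with the constant $c_{d,\lambda}^2\mathcal C^{-2}$. This statement is affinely invariant, so assume $E\subset K\subset dE$. Spectra here refer to the kernel $e^{2\pi i\xi\cdot x}$.

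Join two nodes if their distance is at most $r$. This graph has degrees less than $\lambda$, so it has a proper colouring with $\lambda$ colours.

Fix $z\in Z$ and a colour $i$. The node $z$, together with the nodes of colour $i$ farther than $r$ from $z$, forms a set that is $C_0d$-separated for $K/(2\lambda)$. By Theorem 1 and duality, there is a function $f_i$ with spectrum in $K/(2\lambda)$ that equals $1$ at $z$ and vanishes on the rest of that set. It satisfies $|f_i|\le c_d^{-1/2}$ on $\mathbb R^d$.

For each node $z'$ with $1<\|z'-z\|_K\le r$, choose $\xi_{z'}\in K-K$ with $\xi_{z'}\cdot(z'-z)=1$. Let $p$ attain $\mathcal C(z)$. Let $h$ be a fixed Schwartz function with spectrum in $E/2$ and $h(0)=1$. Set
$$F_z(x)=p(x-z)\,h(x-z)\prod_{z'}\big(1-\xi_{z'}\cdot(x-z)\big)\prod_{i=1}^\lambda f_i(x).$$
Then $F_z$ has spectrum in $K$, equals $1$ at $z$, and vanishes on $Z\setminus\{z\}$. Moreover,
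$$|F_z(x)|\le C_{d,\lambda}\,\mathcal C\,(1+|x-z|)^{-d-1}.$$
Schur's test gives $\|\sum_z\bar v_zF_z\|_2\le C_{d,\lambda}\mathcal C\|v\|$. Pair this function with $\sum v_z\delta_z$ and apply Cauchy–Schwarz on the Fourier side. This gives the required inequality.

*Upper bound.* Every nonzero $m\in\mathbb Z^d$ has $\|m\|_K>2C_0d$. Otherwise the points $z,z+m,\dots,z+\lambda m$ would violate the hypothesis. By Corollary 3, $K+\mathbb Z^d=\mathbb R^d$, so $K$ contains a fundamental domain. Its translates by $K\cap\mathbb Z^d$ are disjoint and lie in $2K$. Hence
$$|K\cap\mathbb Z^d|\le2^d\operatorname{vol}K .$$

Choose $z$ with $\mathcal C(z)=\mathcal C$. Let $z+x_0,\dots,z+x_j$ be the nodes within distance $1$ of $z$, where $x_0=0$ and $j<\lambda$. They are distinct modulo $\mathbb Z^d$. By Hahn–Banach there are numbers $v_0=1,v_1,\dots,v_j$ such that
$$\Big|\sum_lv_lp(x_l)\Big|\le\mathcal C^{-1}\max_{\|x\|_K\le1}|p(x)|\qquad(\deg p<\lambda).$$

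Fix $\alpha_0\in K$. For $\alpha\in K$, put $\xi=\alpha-\alpha_0$. Let $\pi_\xi$ be the Hermite interpolant of $s\mapsto e^{2\pi is}$ at the points $\xi\cdot x_l\in[-1,1]$. Newton's formula bounds it on $[-1,1]$ by $\sum_n(4\pi)^n/n!=e^{4\pi}$. Taking $p(x)=\pi_\xi(\xi\cdot x)$ gives
$$\Big|\sum_lv_le^{-2\pi i\alpha_0\cdot x_l}e^{2\pi i\alpha\cdot x_l}\Big|\le e^{4\pi}/\mathcal C .$$
Square, sum over $\alpha\in K\cap\mathbb Z^d$, and use $\|v\|\ge1$. ∎

## References

- [AL] D. Aldous, R. Lyons, Processes on unimodular random networks, *Electron. J. Probab.* 12 (2007).
- [AS] U. Angehrn, Y.-T. Siu, Effective freeness and point separation for adjoint bundles, *Invent. Math.* 122 (1995).
- [Ba] W. Banaszczyk, Inequalities for convex bodies and polar reciprocal lattices in $\mathbb R^n$ II, *Discrete Comput. Geom.* 16 (1996).
- [BKL] C. Baiocchi, V. Komornik, P. Loreti, Ingham type theorems and applications to control theory, *Boll. Unione Mat. Ital.* (8) 2-B (1999).
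- [BLPS] W. Banaszczyk, A. Litvak, A. Pajor, S. Szarek, The flatness theorem for nonsymmetric convex bodies via the local theory of Banach spaces, *Math. Oper. Res.* 24 (1999).
- [DB] N. Diab, D. Batenkov, Spectra of multivariate Vandermonde matrices and min-max error bounds for the high-dimensional super-resolution problem, arXiv:2610.24670.
- [GR] R. Gunning, H. Rossi, *Analytic Functions of Several Complex Variables*, Prentice-Hall, 1965.
- [Ha] J. Han, A linear bound for Fujita's freeness conjecture, arXiv:2609.01574.
- [He] S. Helmke, On Fujita's conjecture, *Duke Math. J.* 88 (1997).
- [Hö] L. Hörmander, $L^2$ estimates and existence theorems for the $\bar\partial$ operator, *Acta Math.* 113 (1965).
- [In] A. E. Ingham, Some trigonometrical inequalities with applications to the theory of series, *Math. Z.* 41 (1936).
- [JM] S.-Y. Jow, E. Miller, Multiplier ideals of sums via cellular resolutions, *Math. Res. Lett.* 15 (2008).
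- [KL] R. Kannan, L. Lovász, Covering minima and lattice-point-free convex bodies, *Ann. of Math.* 128 (1988).
- [KMPO] S. Kunis, H. M. Möller, T. Peter, U. von der Ohe, Prony's method under an almost sharp multivariate Ingham inequality, *J. Fourier Anal. Appl.* 24 (2018).
- [KN] S. Kunis, D. Nagel, On the smallest singular value of multivariate Vandermonde matrices with clustered nodes, *Linear Algebra Appl.* 604 (2020).
- [KNS] S. Kunis, D. Nagel, A. Strotmann, Multivariate Vandermonde matrices with separated nodes on the unit circle are stable, *Appl. Comput. Harmon. Anal.* 58 (2022).
- [Li] W. Li, Nonharmonic multivariate Fourier transforms and matrices: condition numbers and hyperplane geometry, *Appl. Comput. Harmon. Anal.* 79 (2025).
- [LM] A. Libgober, M. Mustață, Sequences of LCT-polytopes, *Math. Res. Lett.* 18 (2011).
- [LRR] B. Letwin, V. Reis, T. Rothvoss, Strongly log-concave measures and lattices, arXiv:2610.29238.
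- [OU] A. Olevskii, A. Ulanovskii, On multi-dimensional sampling and interpolation, arXiv:1304.0648.
- [Pi] G. Pisier, *The Volume of Convex Bodies and Banach Space Geometry*, Cambridge University Press, 1989.
- [RR] V. Reis, T. Rothvoss, The subspace flatness conjecture and faster integer programming, arXiv:2303.14605.
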